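\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\dG}{\mathfrak d_\Gamma}
\newcommand{\B}{\mathsf B}
\newcommand{\ed}{\mathsf e}
\newcommand{\rr}{\mathsf r}
\newcommand{\vv}{\mathsf v}
\newcommand{\pp}{\mathrm p}
\newcommand{\oo}{\mathrm o}
\newcommand{\ttt}{\mathrm t}
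\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\crr}{cr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Parameters and mixing for locally homogeneous Axiom A flows]{Locally homogeneous Axiom A flows:\\ the range of parameters and exponential mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Delarue, Monclair and Sanders attached a domain of discontinuity and an Axiom A flow to every torsion-free Anosov subgroup $\Gamma$ and every character of the Levi subgroup in a certain open cone. We show that a domain exists for every non-zero character, and that their cone is, up to sign, exactly the set of characters for which a domain can meet the limit set. For non-elementary $\Gamma$ and every character in the cone, we prove that the flow is exponentially mixing for all Gibbs measures, with no Zariski density, irreducibility or regularity hypothesis. The proof gives a spectral gap that is uniform over large vector-valued frequencies. This yields zero-free regions for twisted multivariable zeta functions, and an asymptotic expansion for correlations of the multiflow without any Diophantine condition.
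\end{abstract}

\maketitle

\section{Introduction}

Anosov subgroups of semisimple Lie groups generalize convex cocompact groups of rank one. In \cite{DMS1,DMS2}, Delarue, Monclair and Sanders found the matching generalization of the geodesic flow: a family of real analytic Axiom A flows on locally homogeneous manifolds, indexed by an open cone of linear forms. On their basic sets these are the refraction flows of Sambarino \cite{Sam}.

We sharpen this result in two ways. First, we determine the range of parameters for which the construction can be carried out. Second, we show that throughout this range the flows mix exponentially fast for every Gibbs measure. The second statement is posed as an open problem in \cite[\S1.2.3]{DMS2}, and its proof takes up most of the paper.

Throughout, $G$ is a non-compact semisimple real Lie group with finite center and finitely many components, which acts on its complexified Lie algebra by inner automorphisms. We fix a non-empty set $\Theta$ of simple restricted roots, with opposite parabolic subgroups $P^\pm_\Theta$ and Levi subgroup $L_\Theta=M_\Theta A_\Theta$.

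\subsection{Flow spaces}
Let $\F^\pm=G/P_\Theta^\pm$, and let $\F^\pitchfork\simeq G/L_\Theta$ be the space of transverse pairs in $\F^+\times\F^-$. For a proper subspace $\fh$ of $\fa_\Theta=\operatorname{Lie}A_\Theta$, put
\[
\LL_\fh:=G/M_\Theta\exp\fh,\qquad \pp:\LL_\fh\to\F^\pitchfork .
\]
The group $A_\Theta$ acts on $\LL_\fh$ from the right. For $\fh=0$ this is the multiflow of \cite{DMS2}. An additive character $\mathbf b\ne0$ of $L_\Theta$ corresponds to a form $\psi=d_e\mathbf b\in\fa_\Theta^*$. The flow space of $\mathbf b$ is $\LL_\psi:=\LL_{\ker\psi}$, and its flow $\phi^t$ is the action of $\fa_\Theta/\ker\psi\simeq\R$.

Let $\Gamma<G$ be $\Theta$-transverse (see Section \ref{sec:transverse}; Anosov and relatively Anosov subgroups are examples), with limit set $\Lambda$ and limit maps $\xi^\pm:\Lambda\to\F^\pm$. A \emph{domain} in $\LL_\fh$ is a non-empty open $\Gamma\times A_\Theta$-invariant set on which $\Gamma$ acts properly discontinuously. Put
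\begin{align*}
\Lambda^\pitchfork&:=\{(\xi^+(z),\xi^-(z')):z\neq z'\},\\
\Omega_\Gamma&:=\{(x^+,x^-)\in\F^\pitchfork:\ \forall z\in\Lambda,\ x^+\pitchfork\xi^-(z)\text{ or }\xi^+(z)\pitchfork x^-\}.
\end{align*}
Write $\mu_\Theta,\lambda_\Theta:G\to\fa_\Theta$ for the Cartan and Jordan projections, followed by the orthogonal projection to $\fa_\Theta$. A form $\psi\in\fa_\Theta^*$ is \emph{admissible} if it is positive on the non-zero vectors of the limit cone of $\Gamma$.

We use the following results from \cite[Thms.~A, C, Cor.~B]{DMS2}. Suppose that $\Gamma$ is $\Theta$-Anosov, torsion-free and non-elementary, and that $\psi$ is admissible. Then $\pp^{-1}(\Omega_\Gamma)\subset\LL_\psi$ is a domain. The flow on the quotient $\mathcal M_\psi$ is Axiom A, with unique basic set $\K_\psi=\Gamma\backslash\pp^{-1}(\Lambda^\pitchfork)$. Its weak stable and unstable leaves lift to the fibers of the projections to $\F^+$ and $\F^-$. Its closed orbits correspond to the primitive conjugacy classes $[\gamma]$ and have periods $\psi(\lambda_\Theta(\gamma))$. Finally, the quotient $\mathcal N$ of $\pp^{-1}(\Omega_\Gamma)\subset G/M_\Theta$ by $\Gamma$ is a principal $\ker\psi$-bundle over $\mathcal M_\psi$.

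\subsection{Results}

\subsubsection{Domains of discontinuity}

\begin{introthm}\label{thmA}
Let $\Gamma<G$ be $\Theta$-transverse and non-elementary, and let $\fh\subsetneq\fa_\Theta$.
\begin{enumerate}
\item The space $\LL_\fh$ contains a domain. In particular, $\LL_\psi$ does for every $\psi\ne0$.
\item The following are equivalent:
\begin{enumerate}
\item $\mu_\Theta(\gamma)\to\infty$ in $\fa_\Theta/\fh$ as $\gamma\to\infty$ in $\Gamma$;
\item $\pp^{-1}(\Omega_\Gamma)\subset\LL_\fh$ is a domain;
\item some domain in $\LL_\fh$ meets $\pp^{-1}(\Lambda^\pitchfork)$.
\end{enumerate}
\item If $\Gamma$ is $\Theta$-Anosov and torsion-free and $\fh=\ker\psi$, these conditions hold if and only if $\psi$ or $-\psi$ is admissible.
\end{enumerate}
\end{introthm}

The construction of \cite{DMS2} was extended to transverse groups by Guedes Bonthonneau--Lefeuvre--Weich \cite[\S7]{BLW} and Edwards--Lee--Oh \cite[Thm.~3.3]{ELO}, after work of Kim--Oh--Wang \cite{KOW} on the limit set. The implication (a)$\Rightarrow$(b) is essentially theirs. Theorem \ref{thmA} adds existence for all parameters and the converse implications. Its proof is elementary.

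\subsubsection{Dynamics of quotient flows}
In the remaining results, \emph{$\Gamma$ is a torsion-free non-elementary $\Theta$-Anosov subgroup and $\psi$ is admissible}. For a H\"older function $F:\K_\psi\to\R$, let $m_F$ be its equilibrium (Gibbs) measure. Our main result is the following.

\begin{introthm}\label{thmB}
For every H\"older potential $F$ and every $\kappa\in(0,1]$ there are $C,c>0$ such that, for all $f_1,f_2\in C^\kappa(\K_\psi)$ and $t\geq0$,
\[
\Big|\int f_1\cdot (f_2\circ\phi^t)\,dm_F-\int f_1\,dm_F\int f_2\,dm_F\Big|\leq Ce^{-ct}\|f_1\|_{C^\kappa}\|f_2\|_{C^\kappa}.
\]
\end{introthm}

Two cases were known. Irreducible projective Anosov subgroups of $\mathrm{SL}(d,\R)$ were treated for all Gibbs measures in \cite{DMS1}, using a theorem of Stoyanov \cite{Sto}. Chow--Sarkar \cite{CS} treated the measure of maximal entropy when $\Gamma$ is Zariski dense and $\psi$ avoids certain hyperplanes. The hypotheses of Theorem \ref{thmB} cannot be weakened: for cyclic $\Gamma$ the set $\K_\psi$ consists of closed orbits, and by Theorem \ref{thmA} no domain meets the limit set unless $\pm\psi$ is admissible.

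\subsubsection{Multiflows}
The only degenerate frequencies in our estimates are those in the subspace
\[
\dG:=\{\eta\in\fa_\Theta^*:\ \eta\circ\lambda_\Theta:\Gamma\to\R\text{ is a homomorphism}\}.
\]
It contains no admissible form, since a homomorphism cannot be positive on both $\gamma$ and $\gamma^{-1}$. If $G$ is algebraic and $\Gamma$ is Zariski dense, then $\dG=0$. Indeed, $[\Gamma,\Gamma]$ is then Zariski dense in the identity component, so its limit cone has non-empty interior \cite{Ben}.

Let $\widehat m_F$ be the lift of $m_F$ to $\mathcal N$ by Lebesgue measure on the fibers.

\begin{introthm}\label{thmC}
Suppose that $\dG=0$. For every H\"older potential $F$ there are $c_F>0$ and $\vv\in\fa_\Theta$ with $\psi(\vv)=1$ such that, for all $f_1,f_2\in C_c^\infty(\mathcal N)$, there is an asymptotic expansion
\[
\int f_1(x)f_2(x\exp(t\vv))\,d\widehat m_F(x)\sim t^{-(|\Theta|-1)/2}\sum_{j\geq0}c_j(f_1,f_2)\,t^{-j}\qquad(t\to+\infty),
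\]
with $c_0(f_1,f_2)=c_F\int f_1\,d\widehat m_F\int f_2\,d\widehat m_F$.
\end{introthm}

For $F=0$, which gives the Bowen--Margulis--Sullivan measure, such an expansion was obtained in \cite[Thm.~1.8]{BLW} for Zariski dense groups that satisfy a Diophantine condition.

\subsubsection{Ruelle zeta functions}
Let $h$ be the topological entropy of $\phi^t$ on $\K_\psi$. For a finite dimensional unitary representation $\rho$ of $\Gamma$ and $\varsigma\in\fa_\Theta^*\otimes\C$, consider the product over primitive conjugacy classes
\[
\zeta_\rho(\varsigma)=\prod_{[\gamma]}\det\big(1-e^{-\varsigma(\lambda_\Theta(\gamma))}\rho(\gamma)\big)^{-1}.
\]

\begin{introthm}\label{thmD}
There are $\eps,R>0$, independent of $\rho$, such that $\zeta_\rho$ continues holomorphically and without zeros to
\[
\{\varsigma:\ |\re\varsigma-h\psi|<\eps,\ \dist(\im\varsigma,\dG)>R\}.
\]
Moreover, for some $\eps'>0$ the only zero or pole of $s\mapsto\zeta_1(s\psi)$ in $\re s>h-\eps'$ is a simple pole at $h$, and
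\[
\#\{[\gamma]\text{ primitive}:\psi(\lambda_\Theta(\gamma))\leq T\}=\operatorname{li}(e^{hT})+O(e^{(h-\eps')T}).
\]
\end{introthm}

The subspace $\dG$ has to be excluded: for $\eta\in\dG$ and $\rho=e^{i\eta\circ\lambda_\Theta}$, the function $\zeta_\rho$ has a pole at $h\psi+i\eta$. For Zariski dense $\Gamma$, the one-variable statements are due to Chow--Sarkar \cite{CS}.

\subsection{Further questions}
Our constants are not effective, because Section \ref{sec:cr} uses Noetherianity and Baire's theorem. We do not treat mixing for relatively Anosov groups, or for compact extensions such as frame flows.

\subsection{Structure of the paper and proof strategy}
After the preliminaries of Sections \ref{sec:background} and \ref{sec:coding}, we prove Theorem \ref{thmA} in Section \ref{sec:domains}. Theorems \ref{thmB}--\ref{thmD} are deduced in Section \ref{sec:dynamics} from an estimate of Dolgopyat type \cite{Dol}, Theorem \ref{thm:gap}. Section \ref{sec:example} contains an example.

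The temporal distance function of the flow is a linear combination of logarithms of cross ratios. Without Zariski density, its terms may cancel. We do not analyze these cancellations. Instead we \emph{define} the size of a cylinder as the largest temporal distance that it carries, so that non-integrability at each scale holds by definition. What must be proved is that this size varies regularly from one cylinder to the next. This is done in Section \ref{sec:cr}, by viewing the renormalized temporal distances as a finite dimensional analytic family and using the ideal that they generate. The use of such ideals goes back to Bautin; see Fran\c coise--Yomdin \cite{FY}.

Section \ref{sec:gap} then reduces Dolgopyat's argument to two inequalities in $L^2$. Working with cylinders of a prescribed size is an idea of Stoyanov \cite{Sto}. The cancellation step is close in spirit to Dyatlov--Jin \cite{DJ}, and uniformity in unitary twists appears in Oh--Winter \cite{OW}. For random walks on split groups, a gap at vector-valued frequencies was proved by Li \cite{Li} using sum-product estimates.

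\section{Background}\label{sec:background}

\subsection{Linear representations}
For $\alpha\in\Theta$, fix an irreducible proximal representation $V_\alpha$ of $G$ whose highest restricted weight $\chi_\alpha$ is a positive multiple of the fundamental weight of $\alpha$. Give it a Euclidean norm adapted to the Cartan decomposition; see \cite[Ch.~6]{BQ} and \cite[\S3]{GGKW}. The $\chi_\alpha$ form a basis of $\fa_\Theta^*$, and we write $\eta=\sum\eta_\alpha\chi_\alpha$. The numbers $\chi_\alpha(\mu_\Theta(g))$ and $\chi_\alpha(\lambda_\Theta(g))$ are the logarithms of the norm $\|g\|_\alpha$ and of the spectral radius of $g$ on $V_\alpha$.

There are equivariant analytic maps $\F^+\to\mathbb P(V_\alpha)$ and $\F^-\to\mathbb P(V_\alpha^*)$. We denote a unit vector representing the image of $x$ by $x_\alpha$. Then $x^+\pitchfork x^-$ if and only if $x^-_\alpha(x^+_\alpha)\ne0$ for all $\alpha\in\Theta$. Define a cocycle $\B:G\times\F^+\to\fa_\Theta$ by $\chi_\alpha(\B(g,x))=\log\|gx_\alpha\|$. In Hopf coordinates, $\LL_\fh\simeq\F^\pitchfork\times\fa_\Theta/\fh$, the group $A_\Theta$ acts by translations, and
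\begin{equation}\label{eq:hopf}
g(x^+,x^-,s)=(gx^+,gx^-,s+\B(g,x^+)).
\end{equation}

\subsection{Transverse and Anosov subgroups}\label{sec:transverse}
A discrete subgroup $\Gamma$ is \emph{$\Theta$-transverse} if two conditions hold. Each $\alpha\in\Theta$ tends to infinity on the Cartan projections of $\Gamma$. Distinct points of the limit set $\Lambda$, taken in the flag manifold of type $\Theta\cup\iota_{\mathrm o}(\Theta)$, are transverse. Here $\iota_{\mathrm o}$ is the opposition involution. The following facts are standard \cite{KLP,CZZ,GGKW}.

The projections $\xi^\pm:\Lambda\to\F^\pm$ satisfy $\xi^+(z)\pitchfork\xi^-(z')$ for $z\neq z'$. Every sequence of distinct elements of $\Gamma$ has a subsequence $(\gamma_k)$ with \emph{poles} $z_+,z_-\in\Lambda$. This means that $\gamma_kx\to\xi^\pm(z_+)$ locally uniformly on $\{x\in\F^\pm:x\pitchfork\xi^\mp(z_-)\}$, and that the same holds for $\gamma_k^{-1}$ with $z_+$ and $z_-$ exchanged. Every limit of $\gamma_k/\|\gamma_k\|_\alpha$ has rank one and kernel $\ker\xi^-(z_-)_\alpha$. Consequently
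\begin{equation}\label{eq:Bmu}
\B(\gamma_k,x_k)=\mu_\Theta(\gamma_k)+O(1)\qquad\text{if }x_k\to x\pitchfork\xi^-(z_-).
\end{equation}
If $\Gamma$ is \emph{non-elementary}, that is $\#\Lambda\geq3$, then $\Lambda$ is perfect and $\Gamma$ acts minimally on it.

If $\Gamma$ is $\Theta$-Anosov, then $\Lambda\simeq\partial_\infty\Gamma$, and the pairs $(\gamma^+,\gamma^-)$ of fixed points of infinite order elements are dense in $\Lambda^2$. Such an element is proximal on $V_\alpha$ and on $V_\alpha^*$. Its attracting line is spanned by $\xi^\pm(\gamma^+)_\alpha$, and the basin contains $\xi^\pm(z)_\alpha$ for all $z\neq\gamma^-$. For $z,z'\in\Lambda$ and $Y\in\operatorname{End}V_\alpha$ we write
\[
\langle z',Yz\rangle_\alpha:=\xi^-(z')_\alpha\big(Y\xi^+(z)_\alpha\big).
\]
This number is defined up to sign.

\subsection{Subshifts and transfer operators}
Consider a finite directed graph that is strongly connected and aperiodic. A finite path $w$ has an origin $\oo(w)$, a terminus $\ttt(w)$ and a length $|w|$. Vertices are paths of length $0$. Let $\Sigma_a^+$ and $\Sigma_a^-$ be the sets of infinite paths that start, respectively end, at the vertex $a$. Put $\Sigma^+=\bigsqcup\Sigma_a^+$ and $\Sigma=\bigsqcup\Sigma_a^-\times\Sigma_a^+$, with shift $\sigma$, and let $[w]=w\Sigma^+_{\ttt(w)}$. Concatenations are always assumed to be paths. Birkhoff sums of a function $\varphi$ are written $\varphi_n$.

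For $x,x'\in\Sigma_a^\pm$, let $n(x,x')$ be the number of edges that they share, counted from $a$. For $\beta\in(0,1)$ and $f$ on $\Sigma^+$, put
\[
|f|_\beta=\max_a\sup_{x\neq x'\in\Sigma_a^+}\frac{|f(x)-f(x')|}{\beta^{n(x,x')}},\qquad\|f\|_\beta=\|f\|_\infty+|f|_\beta .
\]
Given unitary matrices $U_\ed$ attached to the edges, define an operator on vector-valued functions by
\[
\T_{\varphi,U}f(x)=\sum_{\ed}e^{\varphi(\ed x)}U_\ed f(\ed x).
\]
We omit $U$ when it is trivial.

A real H\"older function $\varphi$ is \emph{normalized} if $\T_\varphi1=1$. Its equilibrium measure $\nu$ then satisfies $\T_\varphi^*\nu=\nu$. Put $p_u(x)=e^{\varphi_{|u|}(ux)}$, so that $\sum_{|u|=n}p_u=1$ and $\nu[uw]=\int_{[w]}p_u\,d\nu$. If $\|\varphi\|_\beta\leq M$, then
\begin{equation}\label{eq:gibbs}
\begin{gathered}
p_u\geq e^{-M|u|},\qquad|\log p_u(x)-\log p_u(x')|\leq C\beta^{n(x,x')},\\
\nu[uw]\asymp p_u(x)\nu[w]\quad(x\in[w]),\qquad\nu[wv]\geq ce^{-M|v|}\nu[w],
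\end{gathered}
\end{equation}
with constants depending only on $M$, $\beta$ and the graph.

We use three further facts from \cite[Chs.~2, 4]{PP}. The leading eigenvalue and eigenfunction of $\T_\varphi$ are simple and depend analytically on $\varphi$. The first two derivatives of the pressure are the mean and the variance, and the variance vanishes only for functions cohomologous to a constant. For $\varphi$ normalized and $g$ real, $\T_{\varphi+ig}$ has spectral radius less than $1$ unless $g$ is cohomologous to a constant modulo $2\pi$, in which case the spectral radius equals $1$.

\section{A symbolic model}\label{sec:coding}

Except in Section \ref{sec:domains}, $\Gamma$ and $\psi$ are from now on as in Theorem \ref{thmB}.

By Bowen's theorem \cite{Bow}, there are a graph as above and H\"older maps $\pi:\Sigma\to\K_\psi$ and $\rr:\Sigma\to\R_{>0}$ with $\phi^{\rr(x)}\pi(x)=\pi(\sigma x)$, such that the suspension maps onto $\K_\psi$ with fibers of bounded cardinality. The vertices correspond to small Markov rectangles. Lifting each rectangle to $\LL_\psi$, we obtain a H\"older lift $\tilde\pi$ of $\pi$ and elements $g_\ed\in\Gamma$ such that
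\begin{equation}\label{eq:lift}
\phi^{\rr(x)}\tilde\pi(x)=g_{x_0}\tilde\pi(\sigma x),
\end{equation}
where $x_0$ is the first edge of the future of $x$. For $w=\ed_1\cdots\ed_n$ put $g_w=g_{\ed_1}\cdots g_{\ed_n}$.

Write $\pp(\tilde\pi(x))=(\xi^+(z^+(x)),\xi^-(z^-(x)))$. Sequences with the same future lie on the same weak stable leaf, and sequences with the same past lie on the same weak unstable leaf. So $z^\pm$ is a map on $\bigsqcup\Sigma_a^\pm$. The compact sets $z^+(\Sigma_a^+)$ and $z^-(\Sigma_a^-)$ are disjoint, and
\[
z^+(wx)=g_wz^+(x),\qquad z^-(yw)=g_w^{-1}z^-(y).
\]
Inside brackets and cross ratios we write $x$ for $z^+(x)$ and $y$ for $z^-(y)$. Fix $\theta\in(0,1)$ such that the maps $\xi^\pm\circ z^\pm$ are Lipschitz for the distance $\theta^{n(\cdot,\cdot)}$.

\begin{lem}\label{lem:coding}
Each set $z^\pm(\Sigma_a^\pm)$ has non-empty interior in $\Lambda$. We have $g_w\to\infty$ as $|w|\to\infty$, and there is $c>0$ such that
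\begin{equation}\label{eq:dom}
|\langle y,g_wx\rangle_\alpha|\geq c\|g_w\|_\alpha\qquad\text{for all }w,\ y\in\Sigma^-_{\oo(w)},\ x\in\Sigma^+_{\ttt(w)},\ \alpha\in\Theta.
\end{equation}
\end{lem}

\begin{proof}
Countably many translates of the sets $z^+(\Sigma_a^+)\times z^-(\Sigma_a^-)$ cover the pairs of distinct points of $\Lambda$. By Baire's theorem, one of these sets has non-empty interior. By strong connectedness, each $z^\pm(\Sigma^\pm_b)$ contains a translate of each $z^\pm(\Sigma_a^\pm)$. This proves the first claim. The second follows from \eqref{eq:lift}, because the flow on $\LL_\psi$ is proper.

The vector $g_w\xi^+(z^+(x))_\alpha$ represents $z^+(wx)$, which is uniformly transverse to $z^-(y)$. So it suffices to bound its norm from below by $c\|g_w\|_\alpha$. If this failed, it would fail along paths $w_k$ from $a$ to $b$ such that $(g_{w_k})$ has poles $z_\pm$. Choose $y\in\Sigma_a^-$ with $z^-(y)\ne z_+$. Then $z_-=\lim z^-(yw_k)$ lies in $z^-(\Sigma_b^-)$, and hence outside $z^+(\Sigma_b^+)$. This contradicts \eqref{eq:Bmu}.
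\end{proof}

Choose a reference past $y^a\in\Sigma_a^-$ for each vertex. Define H\"older maps $\mathsf k,\tau:\Sigma^+\to\fa_\Theta$ by
\begin{gather*}
\chi_\alpha(\mathsf k(x))=-\log|\langle y^a,x\rangle_\alpha|\qquad(x\in\Sigma_a^+),\\
\tau(\ed x)=\B\big(g_\ed,\xi^+(z^+(x))\big)+\mathsf k(x)-\mathsf k(\ed x).
\end{gather*}
For $|w|=n$ we get
\begin{equation}\label{eq:tau}
\chi_\alpha(\tau_n(wx))=\log\left|\frac{\langle y^{\oo(w)},g_wx\rangle_\alpha}{\langle y^{\ttt(w)},x\rangle_\alpha}\right|.
\end{equation}
By \eqref{eq:dom}, $\tau_n(wx)=\mu_\Theta(g_w)+O(1)$. Applying this to the powers of a closed path $w$ gives $\tau_n(www\cdots)=\lambda_\Theta(g_w)$.

On $\Sigma\times\fa_\Theta/\fh$, consider the map $\hat\sigma(x,s)=(\sigma x,s-\tau(x))$, and put
\[
\Pi(x,s)=\Gamma\cdot\big(\xi^+(z^+(x)),\xi^-(z^-(x)),s+\mathsf k(x)\big)\in\Gamma\backslash\pp^{-1}(\Lambda^\pitchfork).
\]
By \eqref{eq:hopf}, $\Pi\circ\hat\sigma=\Pi$, and $\Pi$ commutes with translations in $s$. For $\fh=\ker\psi$, the map $\Pi$ differs from Bowen's coding by a H\"older shift of the time coordinate. In particular, $\psi(\tau)$ is cohomologous to $\rr$, so $\psi(\tau_n)\geq cn-C$.

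\section{Domains of discontinuity}\label{sec:domains}

In this section $\Gamma$ is $\Theta$-transverse and non-elementary. The set $\Omega_\Gamma$ is $\Gamma$-invariant and contains $\Lambda^\pitchfork$. It is open because $\Lambda$ is compact.

\begin{lem}\label{lem:dichotomy}
Let $(\gamma_k)$ have poles $z_\pm$. Suppose that $x_k\to x\in\Omega_\Gamma$ and $y_k:=\gamma_kx_k\to y\in\F^\pitchfork$. Then one of the following holds:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $y^+=\xi^+(z_+)$ and $\B(\gamma_k,x_k^+)=\mu_\Theta(\gamma_k)+O(1)$;
\item $x^+=\xi^+(z_-)$ and $\B(\gamma_k,x_k^+)=-\mu_\Theta(\gamma_k^{-1})+O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $x^+\pitchfork\xi^-(z_-)$, then (i) holds by \eqref{eq:Bmu}. Otherwise $\xi^+(z_-)\pitchfork x^-$, so $y^-=\xi^-(z_+)$, and therefore $y^+\pitchfork\xi^-(z_+)$. Now (ii) follows by applying the first case to $\gamma_k^{-1}$ and $y_k^+$, since $\B(\gamma_k,x_k^+)=-\B(\gamma_k^{-1},y_k^+)$.
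\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
(2) Lemma \ref{lem:dichotomy} and \eqref{eq:hopf} give (a)$\Rightarrow$(b), and (b)$\Rightarrow$(c) is clear.

Suppose that (c) holds. The domain is of the form $\pp^{-1}(O)$, where $O$ contains $\xi^+(O_+)\times\xi^-(O_-)$ for some disjoint non-empty open sets $O_\pm\subset\Lambda$. If (a) fails, there is a sequence $(\gamma_k)$ with poles $z_\pm$ such that $\mu_\Theta(\gamma_k)$ is bounded modulo $\fh$. Multiplying on both sides by fixed elements changes $\mu_\Theta$ by a bounded amount. So by minimality we may assume that $z_\pm\in O_\pm$. Pick $u_\pm\in O_\pm$ and put $x_k=(\xi^+(u_+),\gamma_k^{-1}\xi^-(u_-))$. Then
\[
x_k\to(\xi^+(u_+),\xi^-(z_-))\in O,\qquad\gamma_kx_k\to(\xi^+(z_+),\xi^-(u_-))\in O.
\]
By \eqref{eq:Bmu}, $\B(\gamma_k,x_k^+)$ is bounded modulo $\fh$. This contradicts proper discontinuity.

(1) Suppose first that $\xi^+(\Lambda)\neq\F^+$, and let $O=\{x\in\Omega_\Gamma:x^+\notin\xi^+(\Lambda)\}$. This set is open and invariant. Since $\F^+$ is connected, some $\xi^+(z)$ is a boundary point of $\xi^+(\Lambda)$. Perturbing $(\xi^+(z),\xi^-(z'))\in\Omega_\Gamma$, where $z'\ne z$, shows that $O\neq\emptyset$. By Lemma \ref{lem:dichotomy}, $\Gamma$ acts properly discontinuously on $O$. Hence $\pp^{-1}(O)$ is a domain.

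If $\xi^+(\Lambda)=\F^+$, then all points of $\F^+$ but one are transverse to $\xi^-(z)$. So $P_\Theta^-$ has two orbits in $\F^+$. In the Bruhat decomposition, the identity and the simple reflections of the roots in $\Theta$ give distinct orbits. Hence $|\Theta|=1$ and $\fh=0$. Condition (a) then holds by the definition of transversality.

(3) If $\pm\psi$ is admissible, then (b) holds by \cite[Thm.~A]{DMS2}. Conversely, assume (a). Take the coding of Section \ref{sec:coding} for the admissible form $\sum\chi_\alpha$. Since $\tau_{|w|}=\mu_\Theta(g_w)+O(1)$ on $[w]$, there is $n$ such that $|\psi(\tau_n)|\geq1+\|\psi(\tau)\|_\infty$ everywhere. The shift changes $\psi(\tau_n)$ by at most $2\|\psi(\tau)\|_\infty$. So its sign is a continuous invariant function, and is therefore constant.

After changing the sign of $\psi$ if necessary, we get $\psi(\lambda_\Theta(g_w))\geq|w|/n$ for every closed path $w$. The Jordan projection of $g_w$ has norm $O(|w|)$, and every $\gamma\ne1$ has a positive power conjugate to some such $g_w$. Thus $\psi\geq c\|\cdot\|$ on the limit cone.
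\end{proof}

\section{Cross ratios}\label{sec:cr}

For $\eta\in\fa_\Theta^*$ and points of $\Lambda$ with $\{z_1,z_2\}\cap\{z_3,z_4\}=\emptyset$, put
\[
\crr_\eta(z_1,z_2;z_3,z_4)=\sum_{\alpha\in\Theta}\eta_\alpha\log\left|\frac{\langle z_3,z_1\rangle_\alpha\langle z_4,z_2\rangle_\alpha}{\langle z_3,z_2\rangle_\alpha\langle z_4,z_1\rangle_\alpha}\right|.
\]
This function is $\Gamma$-invariant, and it is an additive cocycle in each of the two pairs. By \eqref{eq:tau}, for $|u|=n$,
\begin{equation}\label{eq:taucr}
\eta(\tau_n(ux))-\eta(\tau_n(ux'))=\crr_\eta\big(x,x';y^{\oo(u)}u,y^{\ttt(u)}\big).
\end{equation}
Define the \emph{size} of a path $w$ at frequency $\eta$ by
\[
D_\eta(w):=\max\big\{|\crr_\eta(x,x';y,y')|:\ x,x'\in[w],\ y,y'\in\Sigma^-_{\oo(w)}\big\}.
\]
By invariance, $D_\eta(uw)$ is the same maximum restricted to pasts that end with $u$. In particular, $D_\eta(uwv)\leq D_\eta(w)$.

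We write $\mathcal O$ for the local ring of germs of real analytic functions at a point, and $\fm$ for its maximal ideal. This ring is Noetherian. By Krull's theorem, every ideal satisfies $I=\bigcap_k(I+\fm^k)$.

\subsection{Unique continuation}
Call a function \emph{log-rational} if it has the form $f=R_0+\sum_{j\geq1}c_j\log|R_j|$, where the sum is finite, $c_j\in\R$, and the $R_j$ are real rational functions. It is \emph{regular} at a point if no denominator vanishes there and $R_j\neq0$ there for $j\geq1$.

\begin{lem}\label{lem:uc}
Let $T\in\mathrm{GL}(d,\R)$ have spectral radius less than $1$. Let $f$ be log-rational on $\R^d$ and regular at $0$ and at $v$. If $f(T^nv)=0$ for all large $n$, then $f(v)=0$.
\end{lem}

\begin{proof}
The Zariski closure $H$ of $\langle T\rangle$ is an abelian Lie group with finitely many components. So $T^j=e^X$ for some $j\geq1$ and $X\in\operatorname{Lie}H$. Let $I\subset\mathcal O$ be the ideal of germs at $0$ that vanish at $T^nv$ for all large $n$. It is invariant under $T^{\pm1}$. The linear group acts algebraically on $\mathcal O/\fm^k$, so $I+\fm^k$ is $H$-invariant for every $k$. By Krull's theorem, $I$ is $H$-invariant.

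Thus, for each $s\in[0,1)$, the function $g(t)=f(e^{tX}v)$ vanishes at $s+n$ for all large integers $n$. Since $e^{tX}v\to0$, the function $g$ is analytic on a half-line. It has uncountably many zeros there, so it vanishes there.

Now $g=g_0+\sum c_j\log|g_j|$, where the $g_j$ are meromorphic on $\C$. The meromorphic function $g'=g_0'+\sum c_jg_j'/g_j$ vanishes on a half-line, hence everywhere. Near any $t_0\in\R$, the function $g$ is the sum of a polar part, a multiple of $\log|t-t_0|$ and an analytic function. The first two vanish because $g'=0$. So $g$ extends analytically to $\R$, and $f(v)=g(0)=0$.
\end{proof}

\begin{cor}\label{cor:uc}
Let $f$ be log-rational on $\prod\mathbb P(V_\alpha)$ or on $\prod\mathbb P(V_\alpha^*)$. View it as a function on $\Lambda$ through $\xi^+$ or $\xi^-$. If $f$ is regular and zero on a non-empty open set $O\subset\Lambda$, then it vanishes at every $z\in\Lambda$ at which it is regular.
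\end{cor}

\begin{proof}
Choose $\gamma\in\Gamma$ with $\gamma^+\in O$ and $\gamma^-\ne z$. The basin of attraction of $\gamma$ in the product of projective spaces is an affine chart, in which $\gamma$ is a linear contraction. Since $\gamma^nz\in O$ for large $n$, Lemma \ref{lem:uc} applies.
\end{proof}

\begin{prop}\label{prop:nondeg}
There is $c>0$ such that $D_\eta(a)\geq c\dist(\eta,\dG)$ for all $\eta$ and all vertices $a$.
\end{prop}

\begin{proof}
The map $\eta\mapsto D_\eta(a)$ is a seminorm, so it suffices to show that its kernel lies in $\dG$. Suppose that $D_\eta(a)=0$. By Lemma \ref{lem:coding}, $\crr_\eta$ vanishes on a product of four non-empty open sets. Applying Corollary \ref{cor:uc} to one variable after another, we find that $\crr_\eta$ vanishes identically.

Hence $\sum\eta_\alpha\log|\langle z',z\rangle_\alpha|=k(z)+k'(z')$ for $z\neq z'$, for some functions $k,k'$ on $\Lambda$. Replacing $(z,z')$ by $(\gamma z,\gamma z')$ changes the left side by $-\eta(\B(\gamma,\xi^+(z)))$ plus a term independent of $z$. Therefore
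\[
\eta(\B(\gamma,\xi^+(z)))+k(\gamma z)-k(z)
\]
is independent of $z$. Being a cocycle, it is a homomorphism in $\gamma$. At $z=\gamma^+$ it equals $\eta(\lambda_\Theta(\gamma))$.
\end{proof}

\subsection{Regularity of the size function}
Let $P$ be a complex polydisc centered at a real point $q_0$. Let $\mathcal H$ be the Banach space of bounded holomorphic functions on $P$ that are real at real points.

\begin{lem}\label{lem:baire}
Let $I\subset\mathcal O$ be the ideal generated by the germs at $q_0$ of $f_1,\dots,f_l\in\mathcal H$. There are $C>0$ and a real neighborhood of $q_0$ on which $|f|\leq C\|f\|_{\mathcal H}\max_j|f_j|$, for every $f\in\mathcal H$ whose germ lies in $I$.
\end{lem}

\begin{proof}
Membership in $I+\fm^k$ is a linear condition on a finite jet. So by Krull's theorem, these functions $f$ form a closed subspace of $\mathcal H$. It is the union of the closed convex symmetric sets
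\[
\{f:\ |f|\leq n\max_j|f_j|\text{ on the real ball }B(q_0,1/n)\}.
\]
By Baire's theorem, one of them contains a ball around $0$ in this subspace.
\end{proof}

\begin{prop}\label{prop:reg}
There is $C_0\geq1$ such that, for all $\eta\in\fa_\Theta^*$, all paths $u,w,v$ and all edges $\ed$,
\[
D_\eta(uwv)\leq C_0\,\theta^{|u|+|v|}D_\eta(w)\qquad\text{and}\qquad D_\eta(w)\leq C_0\,D_\eta(w\ed).
\]
\end{prop}

\begin{proof}
Both inequalities follow from
\begin{equation}\label{eq:both}
D_\eta(uwv)\leq C_0\theta^{|u|+|v|}D_\eta(w\ed).
\end{equation}
We may fix $a=\oo(w)$, $b=\ttt(w)$ and the edge $\ed$, and assume that $|\eta|=1$. For $w$ from $a$ to $b$, put $Y_w=(g_w/\|g_w\|_\alpha)_\alpha\in\prod\operatorname{End}V_\alpha$. Let $\mathcal Q$ be the closure of the set of pairs $(\eta,Y_w)$. It is compact, so it suffices to prove \eqref{eq:both} when $(\eta,Y_w)$ is close to a given point $q_0\in\mathcal Q$.

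For $\omega=(x,x',y,y')$ in $Z:=(\Sigma_b^+)^2\times(\Sigma_a^-)^2$ and a parameter $q=(\eta,Y)$, put
\[
f_\omega(q)=\sum_\alpha\eta_\alpha\log|Q_\alpha|,\qquad Q_\alpha=\frac{\langle y,Y_\alpha x\rangle_\alpha\langle y',Y_\alpha x'\rangle_\alpha}{\langle y,Y_\alpha x'\rangle_\alpha\langle y',Y_\alpha x\rangle_\alpha}.
\]
Then $f_\omega(\eta,Y_w)=\crr_\eta(wx,wx';y,y')$. By \eqref{eq:dom}, the four brackets are bounded away from $0$ on $\mathcal Q\times Z$. So there is a polydisc $P$ around $q_0$ such that the $f_\omega$ form a bounded family in $\mathcal H$. The numerator of $Q_\alpha-1$ is $(y\wedge y')(Y_\alpha x\wedge Y_\alpha x')$, in obvious notation. Therefore
\begin{equation}\label{eq:small}
\|f_\omega\|_{\mathcal H}\leq C\theta^{n(x,x')+n(y,y')}.
\end{equation}

Let $Z'\subset Z$ be defined by $x,x'\in[\ed]$. Let $I\subset\mathcal O$ be the ideal generated by the germs at $q_0$ of the $f_\omega$ with $\omega\in Z'$. It is generated by finitely many of them, say $f_{\omega_1},\dots,f_{\omega_l}$.

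We claim that $f_\omega\in I$ for all $\omega\in Z$. By Krull's theorem, it suffices to show that $\Phi(f_\omega)=0$ for every linear form $\Phi$ on $\mathcal O$ that vanishes on some $I+\fm^k$. Such a form is a finite combination of partial derivatives at $q_0$. Thus $\Phi(f_\omega)$ is a log-rational function of $z^+(x)$ when $x',y,y'$ are fixed, and it is regular on $z^+(\Sigma_b^+)$. The same holds with $x$ and $x'$ exchanged. This function vanishes on $Z'$, and $z^+([\ed])$ has non-empty interior. Applying Corollary \ref{cor:uc} first in $x$ and then in $x'$ proves the claim.

By Lemma \ref{lem:baire} and \eqref{eq:small}, for $q=(\eta,Y_w)$ close to $q_0$ and all $\omega\in Z$,
\[
|f_\omega(q)|\leq C\theta^{n(x,x')+n(y,y')}\max_j|f_{\omega_j}(q)|\leq C\theta^{n(x,x')+n(y,y')}D_\eta(w\ed).
\]
Taking the maximum over $x,x'\in[v]$ and over $y,y'$ ending with $u$ gives \eqref{eq:both}.
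\end{proof}

\section{A uniform spectral gap}\label{sec:gap}

\begin{thm}\label{thm:gap}
Let $\beta\in[\theta,1)$ and $M>0$. There are $C,c,R>0$ with the following property. For every normalized $\varphi$ with $\|\varphi\|_\beta\leq M$, every unitary family $U$, and every $\eta\in\fa_\Theta^*$ with $\dist(\eta,\dG)\geq R$,
\[
\big\|\T^n_{\varphi+i\eta(\tau),U}\big\|_\beta\leq C|\eta|^2e^{-cn}\qquad(n\geq0).
\]
\end{thm}

Write $\T=\T_{\varphi+i\eta(\tau),U}$ and $D=D_\eta$, and let $\|\cdot\|_2$ be the norm of $L^2(\nu)$. In this section, constants depend only on $\beta$, $M$ and the coding. We have
\[
\T^nf(x)=\sum_{|u|=n}p_u(x)e^{i\eta(\tau_n(ux))}U_uf(ux),
\]
where $U_u$ is unitary. In particular, $\T$ does not increase $\|\cdot\|_2$ or $\|\cdot\|_\infty$.

\subsection{An adapted seminorm}
By Proposition \ref{prop:nondeg}, we can choose $R\geq1$ so that $D(a)>1$ for all vertices $a$. Let $\W$ be the set of paths $w$ such that $D(w)\leq1$ and $D>1$ on all proper prefixes of $w$. By Proposition \ref{prop:reg}, $\W$ is finite, its cylinders partition $\Sigma^+$, and
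\begin{equation}\label{eq:stop}
C_0^{-1}<D(w)\leq1\qquad(w\in\W).
\end{equation}
Define
\[
\Lip_w(f)=\sup_{x\neq x'\in[w]}\frac{|f(x)-f(x')|}{\beta^{n(x,x')-|w|}},\qquad S(f)=\Big(\sum_{w\in\W}\nu[w]\Lip_w(f)^2\Big)^{1/2}.
\]
Note that $S(f)\leq|f|_\beta$.

Fix $k$ with $4C_0\theta^k\leq1/(2C_0)$. Let $m\geq k$ be an integer to be chosen later, and take $N\geq m$ with $C_0^{m+1}\theta^N\leq1$. The cylinders $[uw]$ with $|u|=N$ and $w\in\W$ also partition $\Sigma^+$. We have $D(uw)\leq C_0\theta^N$. By Proposition \ref{prop:reg}, deleting the last $m$ edges of $uw$ leaves a path of size at most $1$. So $uw$ has a prefix $w'=w'(uw)\in\W$ with $|w'|\leq N+|w|-m$. It follows that
\begin{equation}\label{eq:contract}
|f(ux)-f(ux')|\leq\beta^m\Lip_{w'}(f)\,\beta^{n(x,x')-|w|}\qquad(x,x'\in[w]).
\end{equation}
Let $\bar f$ be the conditional expectation of $f$ on the partition $\{[uw]\}$. Then $|f-\bar f|\leq\beta^m\Lip_{w'}(f)$ on $[uw]$. Since $\sum_{u,w}\nu[uw]\Lip_{w'}(f)^2=S(f)^2$, we get
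\begin{equation}\label{eq:approx}
\|\bar f\|_2\leq\|f\|_2,\qquad\|f-\bar f\|_2\leq\beta^mS(f).
\end{equation}

\subsection{Two inequalities}
It is essential that the constants $C_1$ and $\eps$ below do not depend on $m$ or $N$.

\begin{lem}\label{lem:LY}
We have $S(\T^Nf)\leq C_1\big(\|f\|_2+\beta^mS(f)\big)$.
\end{lem}

\begin{proof}
Let $x,x'\in[w]$, with $w\in\W$, and let $wv$ be their longest common prefix. By \eqref{eq:taucr} and Proposition \ref{prop:reg},
\[
|\eta(\tau_N(ux))-\eta(\tau_N(ux'))|\leq D(wv)\leq C_0\beta^{|v|}.
\]
Together with \eqref{eq:gibbs} and \eqref{eq:contract}, this gives
\[
\Lip_w(\T^Nf)\leq C\sum_{|u|=N}\frac{\nu[uw]}{\nu[w]}\Big(\big|\bar f|_{[uw]}\big|+\beta^m\Lip_{w'}(f)\Big).
\]
The weights $\nu[uw]/\nu[w]$ sum to $1$. Square, apply the Cauchy--Schwarz inequality, multiply by $\nu[w]$ and sum over $w$.
\end{proof}

\begin{lem}\label{lem:cancel}
There is $\eps\in(0,1)$ such that $\|\T^Nf\|_2\leq(1-\eps)\|f\|_2+\beta^mS(f)$.
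\end{lem}

\begin{proof}
By \eqref{eq:approx} we may assume that $f=\bar f$, and we must show that $\|\T^Nf\|_2\leq(1-\eps)\|f\|_2$. Fix $w\in\W$. Put $q_u=\nu[uw]/\nu[w]$ and $a_u=U_uf|_{[uw]}$, and let $\nu_w$ be the normalized restriction of $\nu$ to $[w]$. For $x\in[w]$ put
\[
g(x)=\T^Nf(x),\qquad\mathcal R(u,x)=e^{i\eta(\tau_N(ux))}a_u-g(x),
\]
and let $\mathcal E^2=\sum_uq_u\int|\mathcal R(u,x)|^2\,d\nu_w(x)$. The variance identity reads
\[
\sum_up_u(x)|a_u|^2-|g(x)|^2=\sum_up_u(x)|\mathcal R(u,x)|^2.
\]
Integrating it and using $p_u\asymp q_u$, we obtain
\begin{equation}\label{eq:var}
\sum_uq_u|a_u|^2-\int|g|^2\,d\nu_w\geq c\,\mathcal E^2.
\end{equation}
We will show that $\sum q_u|a_u|^2\leq C\mathcal E^2$. Inserting this in \eqref{eq:var} and summing over $w$ with weights $\nu[w]$ then proves the lemma.

Choose $\bar x_1,\bar x_2,\bar y_1,\bar y_2$ realizing the maximum $D(w)$. Let $X_j$ be the cylinder of length $|w|+k$ that contains $\bar x_j$. Let $\mathcal U_l$ be the set of paths $u$ of length $N$ whose last $k$ edges agree with those of $\bar y_l$. By \eqref{eq:gibbs} and the invariance of $\nu$,
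\[
\nu_w(X_j)\geq c,\qquad\sum_{u\in\mathcal U_l}q_u\geq c .
\]
We can therefore choose $x_j\in X_j$ with $\sum_uq_u|\mathcal R(u,x_j)|^2\leq C\mathcal E^2$ for $j=1,2$. We can then choose $u_l\in\mathcal U_l$ with $|\mathcal R(u_l,x_j)|\leq C\mathcal E$ for $l,j\in\{1,2\}$.

Put $t_{lj}=\eta(\tau_N(u_lx_j))$. By \eqref{eq:taucr},
\[
\delta:=t_{11}-t_{12}-t_{21}+t_{22}=\crr_\eta\big(x_1,x_2;y^{\oo(u_1)}u_1,y^{\oo(u_2)}u_2\big).
\]
Replace the four arguments one at a time by $\bar x_1,\bar x_2,\bar y_1,\bar y_2$. By additivity and Proposition \ref{prop:reg}, each replacement changes the value by at most $C_0\theta^k$. So \eqref{eq:stop} gives $1/(2C_0)\leq|\delta|\leq1$.

On the other hand, eliminating $a_{u_l}$ from the definition of $\mathcal R$ gives
\[
\big|g(x_2)-e^{i(t_{l2}-t_{l1})}g(x_1)\big|\leq C\mathcal E\qquad(l=1,2).
\]
Hence $|e^{i\delta}-1|\,|g(x_1)|\leq C\mathcal E$, and so $|g(x_1)|\leq C\mathcal E$. Finally, $|a_u|\leq|g(x_1)|+|\mathcal R(u,x_1)|$. Thus $\sum q_u|a_u|^2\leq C\mathcal E^2$.
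\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Choose $m$ with $\beta^m\leq\eps/(8C_1)$. By the two lemmas, $\T^N$ contracts the norm $\|f\|_2+\frac{\eps}{2C_1}S(f)$ by the factor $1-\eps/2$. Hence $\|\T^nf\|_2\leq Ce^{-cn}\|f\|_\beta$.

From \eqref{eq:gibbs} and the H\"older continuity of $\tau$ we have
\[
|\T^nf|_\beta\leq C|\eta|\,\|f\|_\infty+\beta^n|f|_\beta,\qquad\|\T^nf\|_\infty\leq C\|f\|_2+\beta^n|f|_\beta.
\]
The second inequality, applied to $\T^nf$, gives $\|\T^{2n}f\|_\infty\leq C|\eta|e^{-cn}\|f\|_\beta$ after decreasing $c$. The first, applied to $\T^{2n}f$, then gives $\|\T^{3n+j}f\|_\beta\leq C|\eta|^2e^{-cn}\|f\|_\beta$ for $j=0,1,2$.
\end{proof}

\begin{cor}\label{cor:gap}
Let $\beta\in[\theta,1)$, and let $\varphi$ be real with $\|\varphi\|_\beta<\infty$ and pressure $0$. There are $C,c,\delta,R>0$ such that
\[
\|\T^n_{\varphi-\varsigma(\tau),U}\|_\beta\leq C|\varsigma|^2e^{-cn}
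\]
for all $U$, whenever $|\re\varsigma|\leq\delta$ and $\dist(\im\varsigma,\dG)\geq R$.
\end{cor}

\begin{proof}
Conjugate by the leading eigenfunction of $\T_{\varphi-\re\varsigma(\tau)}$ and divide by its eigenvalue. For small $\re\varsigma$, the logarithms of these eigenfunctions and the resulting normalized potentials are bounded in $\|\cdot\|_\beta$. The eigenvalue tends to $1$ as $\re\varsigma\to0$. So Theorem \ref{thm:gap} applies.
\end{proof}

\section{Dynamics on the quotient manifolds}\label{sec:dynamics}

\subsection{Correlations}
We prove Theorems \ref{thmB} and \ref{thmC} together, by the usual Laplace transform method. Let $\fh=\ker\psi$ for the first and $\fh=0$ for the second. Put $E=\fa_\Theta/\fh$ and $d=\dim E-1$. In both cases $\psi\in E^*$ and $E^*\cap\dG=0$. Let $\mathcal J=\Gamma\backslash\pp^{-1}(\Lambda^\pitchfork)$, and let $m$ denote $m_F$ or $\widehat m_F$, respectively.

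By Bowen--Ruelle \cite[\S3]{BR}, $m_F$ is the image of the suspension of the equilibrium measure $\nu$ of a normalized H\"older function $\varphi$ on $\Sigma^+$. Extend $\nu$ to $\Sigma$, and put
\[
\bar\rr=\int\psi(\tau)\,d\nu>0,\qquad\vv=\bar\rr^{-1}\int\tau\,d\nu .
\]
For a suitably normalized Lebesgue measure $ds$ on $E$, we have
\begin{equation}\label{eq:unfold}
\int f\,dm=\bar\rr^{-1}\iint\tilde f\,ds\,d\nu\qquad\text{whenever }f\circ\Pi=\sum_{n\in\Z}\tilde f\circ\hat\sigma^n .
\end{equation}

Fix $\kappa\in(0,1]$. For compactly supported $f$ on $\mathcal J$, let $\|f\|_*$ be the sum of the $C^\kappa$ norms of its derivatives along $E$ of order at most $d+5$. Constants may depend on a compact set containing the support. The next lemma is a form of Sinai's reduction to the one-sided shift.

\begin{lem}\label{lem:sinai}
There are $\beta\in[\theta,1)$ and $\delta>0$ such that every $f$ with $\|f\|_*<\infty$ can be written as in \eqref{eq:unfold}, with $\tilde f$ defined on $\Sigma^+\times E$ and
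\[
\|\partial_s^l\tilde f(\cdot,s)\|_\beta\leq Ce^{-\delta|s|}\|f\|_*\qquad(|l|\leq d+4).
\]
\end{lem}

\begin{proof}
Take a compactly supported smooth function $\chi_0\geq0$ on $\R$ that equals $1$ on $[-\|\psi(\tau)\|_\infty,\|\psi(\tau)\|_\infty]$. View it as a function of $\psi(s)$ on $\Sigma\times E$. Every $\hat\sigma$-orbit meets $\{\chi_0=1\}$, so we may put
\[
g=\frac{\chi_0\cdot f\circ\Pi}{\sum_n\chi_0\circ\hat\sigma^n}.
\]
Then $f\circ\Pi=\sum g\circ\hat\sigma^n$. The function $g$ has compact support, because $\mathcal J\to\K_\psi$ is a principal bundle. Normalize $\|f\|_*=1$. Then $g$ and its $s$-derivatives of order at most $d+5$ have variations $O(\beta_0^n)$ on central cylinders of length $2n$, for some $\beta_0\in[\theta,1)$.

Let $g^{[j]}$ be obtained from $g$ by replacing the edges before time $-j$ with a reference past, and put $g^{[-1]}=0$. The function $g_j=(g^{[j]}-g^{[j-1]})\circ\hat\sigma^j$ is defined on $\Sigma^+\times E$. It is supported in $|s|\leq C(j+1)$ and bounded by $C\beta_0^j$. If $n(x,x')=n$, then
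\[
|g_j(x,s)-g_j(x',s)|\leq C\beta_0^{\max(j,n-j)}\leq C\beta_0^{j/3}\beta_0^{n/3}.
\]
The same bounds hold for the $s$-derivatives of order at most $d+4$. Take $\beta=\beta_0^{1/3}$ and $\tilde f=\sum_jg_j$.
\end{proof}

We increase $\beta$ so that $\|\varphi\|_\beta<\infty$. Let $\vv^\perp\subset E^*$ be the annihilator of $\vv$. It has dimension $d$.

\begin{prop}\label{prop:corr}
There are $\eps,c>0$, a Lebesgue measure $d\eta$ on $\vv^\perp$, and an analytic function $z(\eta)=-Q(\eta)+O(|\eta|^3)$, with $Q$ a positive definite quadratic form, such that
\[
\int f_1(x)f_2(x\exp(t\vv))\,dm(x)=\int_{\eta\in\vv^\perp,\,|\eta|\leq\eps}e^{tz(\eta)}A(\eta)\,d\eta+O\big(e^{-ct}\|f_1\|_*\|f_2\|_*\big).
\]
Here $A$ is analytic and $A(0)=\int f_1\,dm\int f_2\,dm$. For $d=0$, the integral on the right is $A(0)$.
\end{prop}

\begin{proof}
By \eqref{eq:unfold}, the left side equals $\bar\rr^{-1}\sum_{n\in\Z}J_n(t\vv)$, where
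\[
J_n(v)=\iint\tilde f_1(x,s)\,\tilde f_2(\hat\sigma^n(x,s+v))\,ds\,d\nu(x).
\]
Since $\psi(\tau_{n})\geq cn-C$ for $n\geq0$, Lemma \ref{lem:sinai} shows that the terms with $n<0$ contribute $O(e^{-ct})$.

For $\varsigma\in E^*\otimes\C$ with small real part, put $\hat f_j(\varsigma)=\int e^{-\varsigma(s)}\tilde f_j(\cdot,s)\,ds$ and $\T_\varsigma=\T_{\varphi-\varsigma(\tau)}$. The $\hat f_j$ are holomorphic, with $\|\hat f_j(\varsigma)\|_\beta\leq C(1+|\varsigma|)^{-d-4}\|f_j\|_*$. For $n\geq0$,
\[
\int e^{-\varsigma(v)}J_n(v)\,dv=\int\hat f_2(\varsigma)\,\T_\varsigma^n\hat f_1(-\varsigma)\,d\nu .
\]
For $\re\varsigma=\delta\psi$ with $\delta>0$ small, these terms are summable in $n$. Their sum is
\[
H(\varsigma)=\int\hat f_2(\varsigma)\,(1-\T_\varsigma)^{-1}\hat f_1(-\varsigma)\,d\nu .
\]
Fourier inversion gives
\begin{equation}\label{eq:inv}
\sum_{n\geq0}J_n(t\vv)=\int_{\vv^\perp}\frac1{2\pi i}\int_{\re z=\delta}e^{tz}H(z\psi+i\eta)\,dz\,d\eta .
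\end{equation}

By Corollary \ref{cor:gap}, $\|(1-\T_\varsigma)^{-1}\|_\beta=O(|\varsigma|^2)$ when $\re\varsigma$ is small and $\im\varsigma$ is large. For $\eta\in E^*\setminus\{0\}$, the function $\eta(\tau)$ is not cohomologous to a constant modulo $2\pi$. Otherwise the same would hold for all its integer multiples, contradicting Theorem \ref{thm:gap}. So $\T_{i\eta}$ has spectral radius less than $1$, and the variance of $\eta(\tau)$ is positive.

Near $\varsigma=0$, the operator $\T_\varsigma$ has a simple leading eigenvalue $e^{P(\varsigma)}$. For $\eta\in\vv^\perp$,
\[
P(z\psi+i\eta)=-\bar\rr z-\tfrac12\operatorname{Var}_\nu(\eta(\tau))+O(|z|^2+|z||\eta|+|\eta|^3).
\]
The equation $P=0$ thus has a unique small solution $z(\eta)$. It has the stated form, with $Q(\eta)=\operatorname{Var}_\nu(\eta(\tau))/(2\bar\rr)$.

By compactness, we can now choose $\delta_1$, then $\eps$, then $\delta_2$, as follows. For $|\eta|\leq\eps$, the only singularity of $(1-\T_{z\psi+i\eta})^{-1}$ in $|\re z|\leq\delta_1$ is a simple pole at $z(\eta)$, and $|z(\eta)|<\delta_1/2$. For $|\eta|\geq\eps$, there is no singularity in $|\re z|\leq\delta_2$. Move the contour in \eqref{eq:inv} to $\re z=-\delta_1$ or $\re z=-\delta_2$, respectively. The new integrals converge absolutely and are $O(e^{-ct})$.

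The residues give the main term, which defines $A$. At $\eta=0$ the residue is
\[
\bar\rr^{-1}\int\hat f_1(0)\,d\nu\int\hat f_2(0)\,d\nu=\bar\rr\int f_1\,dm\int f_2\,dm ,
\]
which gives the value of $A(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Here $d=0$, so Proposition \ref{prop:corr} is the desired estimate with $\|\cdot\|_*$ in place of the $C^\kappa$ norm. Given $f_j\in C^\kappa$, mollify it along the flow at scale $\ell\leq1$. This changes $f_j$ by $O(\ell^\kappa\|f_j\|_{C^\kappa})$ in the uniform norm. The result has $\|\cdot\|_*$ norm $O(\ell^{-5}\|f_j\|_{C^\kappa})$. Take $\ell=e^{-ct/20}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Here $d=|\Theta|-1$. Apply stationary phase with complex phase \cite[Thm.~7.7.5]{Hor} to the integral in Proposition \ref{prop:corr}. This gives an expansion in the powers $t^{-d/2-j}$, with leading coefficient $A(0)\int e^{-Q(\eta)}d\eta$.
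\end{proof}

\subsection{Zeta functions}

\begin{proof}[Proof of Theorem \ref{thmD}]
Let $U_\ed$ be the transpose of $\rho(g_\ed)$, let $\T=\T_{-\varsigma(\tau),U}$, and take $\beta=\theta$. The function $-h\psi(\tau)$ has pressure $0$. So Corollary \ref{cor:gap} gives $\|\T^n\|_\beta\leq C|\varsigma|^2e^{-cn}$ in a region of the stated form. Put
\[
Z_n=\sum_{w\text{ closed},\,|w|=n}e^{-\varsigma(\lambda_\Theta(g_w))}\operatorname{tr}\rho(g_w).
\]

We estimate $Z_n$ by Ruelle's telescoping argument (cf.\ \cite{PS}). Choose a point $x_w\in[w]$ for each path $w$, with $x_w=www\cdots$ if $w$ is closed and of positive length. Let $(b_l)$ be an orthonormal basis of the representation space, and put
\[
Z_{n,j}=\sum_l\sum_{|w|=j}\big\langle\T^n(1_{[w]}b_l)(x_w),b_l\big\rangle .
\]
Then $Z_{n,n}=Z_n$ and $|Z_{n,0}|\leq C\dim\rho\,\|\T^n\|_\beta$. If $w^-$ is $w$ without its last edge, then $n(x_w,x_{w^-})\geq|w|-1$. Hence
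\begin{align*}
|Z_{n,j}-Z_{n,j-1}|&\leq\beta^{j-1}\|\T^{n-j}\|_\beta\sum_l\sum_{|w|=j}\|\T^j(1_{[w]}b_l)\|_\beta\\
&\leq C\dim\rho\,|\varsigma|^3e^{-c(n-j)}(\beta e^{P})^j,
\end{align*}
where $P$ is the pressure of $-\re\varsigma(\tau)$. For small $\eps$ we have $\beta e^P\leq\beta^{1/2}$. So $\sum_nZ_n/n$ is holomorphic and $O(\dim\rho\,|\varsigma|^3)$ in the region.

The difference $\log\zeta_\rho-\sum Z_n/n$ involves only the closed orbits that meet the boundaries of the rectangles, each with bounded multiplicity. The exponential growth rate of these orbits is strictly less than $h$ \cite{Bow}, \cite[Ch.~9]{PP}. On the limit cone, $\re\varsigma\geq(h-C\eps)\psi$. Thus, for small $\eps$ independent of $\rho$, the difference converges absolutely and is $O(\dim\rho)$. This proves the first assertion.

The flow is mixing by Theorem \ref{thmB}. So $\zeta_1(s\psi)$ is holomorphic and non-zero on a neighborhood of $\{\re s\geq h\}$, except for a simple pole at $h$ \cite[Chs.~6, 9]{PP}. Since $\psi\notin\dG$, the first assertion covers large $|\im s|$, and we obtain the zero-free half-plane. We have also bounded $\log\zeta_1(s\psi)$ polynomially in $|\im s|$ there. These two facts imply the counting asymptotic, by the contour integration argument of Pollicott--Sharp \cite{PS}.
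\end{proof}

\section{An example}\label{sec:example}

Let $\Gamma_0<\mathrm{SL}(2,\R)$ be torsion-free, non-elementary and convex cocompact. Write $\ell(\gamma)$ for the translation length, and let $\mathsf c:\Gamma_0\to\R$ be a small homomorphism. The matrices
\[
\operatorname{diag}\big(e^{\mathsf c(\gamma)}\gamma,\ e^{-2\mathsf c(\gamma)}\big),\qquad\gamma\in\Gamma_0,
\]
form a reducible subgroup $\Gamma<\mathrm{SL}(3,\R)$ that is Anosov for both simple roots. With $\chi_1,\chi_2$ the fundamental weights, the form $\psi=\psi_1\chi_1+\psi_2\chi_2$ has periods
\[
\tfrac12(\psi_1+\psi_2)\,\ell(\gamma)+(\psi_1-\psi_2)\,\mathsf c(\gamma).
\]
So $\dG=\R(\chi_1-\chi_2)$. On this line the two terms of $\crr_\eta$ cancel exactly.

Theorem \ref{thmA} provides a domain in $\LL_\psi$ for every $\psi\neq0$. For $\psi=\chi_1-\chi_2$, it shows that every domain misses the limit set. For admissible $\psi$, Theorem \ref{thmB} gives exponential mixing for all Gibbs measures, although $\Gamma$ is neither irreducible nor Zariski dense.

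\end{document}
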